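\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,enumitem}
\setlist[enumerate,1]{label=(\roman*),leftmargin=*}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\D}{\mathbb D}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}\newcommand{\bE}{\mathbf E}\newcommand{\bk}{\mathbf k}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cH}{\mathcal H}
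\newcommand{\fM}{\mathfrak M}\newcommand{\fN}{\mathfrak N}\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\tri}{\mathrm{tri}}\newcommand{\der}{\mathrm{der}}
\newcommand{\val}{\mathrm{val}}\newcommand{\wt}{\mathrm{wt}}\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\wtl}{\widetilde}\newcommand{\ovl}{\overline}
\newcommand{\zz}{\langle z^{\pm1}\rangle}

\title{Boundedness of trianguline Galois representations\\ and the image of $p$-adic functoriality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the trianguline representations of fixed dimension whose weights lie in an affinoid have bounded height modulo $p$, uniformly in the slope and in the coefficient field. We deduce, by local means, that the trianguline variety is finite over a Fredholm hypersurface and that crystalline points are Zariski dense in every one of its irreducible components. There is no condition on $p$, on the base field or on the residual representation. We then study odd global representations valued in a split reductive group $G$. Under the Taylor--Wiles hypotheses, a generic point of a unitary eigenvariety that comes from a trianguline $G$-valued representation lies in a family of classical points coming from $G$. We also reduce the overconvergent Fontaine--Mazur conjecture for strictly trianguline $G$-valued representations to the classical conjecture and the finiteness of crystalline deformation rings.
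\end{abstract}

\maketitle

\section*{Introduction}

Let $p$ be a prime. The Galois representations carried by an eigenvariety are expected to be exactly the odd, finitely ramified ones that are trianguline at the places above $p$. This is the overconvergent Fontaine--Mazur conjecture. It goes back to Kisin \cite{Kis03}, and Emerton \cite{Eme} proved it for $\GL_{2/\Q}$ under residual hypotheses. Conti \cite{Con21} studies trianguline representations valued in reductive groups with a related aim: to recognize the image of a $p$-adic Langlands transfer from Galois representations alone, as he did for the symmetric cube in \cite{Con19}.

The two problems share an obstacle. An eigenvariety is built from a compact operator, so its components spread over weight space and contain many classical points. A space of trianguline representations comes with no such operator. A priori, one of its components could stay over a small disc that contains no algebraic weight. Our goal is to exclude this by Galois-theoretic means.

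We begin with the local problem. Let $K$ and $E$ be $p$-adic fields, with $E$ large, and let $\cO$ and $\F$ be the ring of integers and the residue field of $E$. Let $R_{\bar r}$ be the framed deformation ring of a continuous representation $\bar r\colon G_K\to\GL_n(\F)$, and set
\[ m=n^2+[K:\Q_p]\,n(n-1)/2. \]
For crystalline representations one has the following result of Kisin and Emerton--Gee.

\begin{mainthm}[{\cite{Kis08}, \cite[Theorem 6.4.4]{EG}}]\label{known}\mbox{ }
\begin{enumerate}
\item For a regular Hodge type $\bk$, the crystalline lifts of $\bar r$ of type $\bk$ are the points of a reduced $\cO$-flat quotient $R_{\bar r}^{\bk}$ of $R_{\bar r}$, which is either zero or of relative dimension $m$.
\item There is a finite set $\mathbf H$ of regular Hodge types such that every continuous $G_K\to\GL_n(\ovl\F_p)$ has a crystalline lift of type in $\mathbf H$.
\end{enumerate}
\end{mainthm}

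The trianguline variety $X_\tri(\bar r)$ of \cite{BHS1} is the Zariski closure of the pairs $(r,\delta)$, where $r$ lifts $\bar r$ and is trianguline of regular parameter $\delta$. It maps to the space $\cW$ of characters of $(\cO_K^\times)^n$. Let $U(\delta)=\prod_i\delta_i(p)^{n+1-2i}$, and let $\D$ be the open unit disc. Our main result says that $X_\tri(\bar r)$ has the shape of an eigenvariety.

\begin{mainthm}[Theorem \ref{local}]\label{mainint}
There is a morphism $g\colon X_\tri(\bar r)\to\D^m$ such that
\[ (g,\ \mathrm{weight},\ U^{-1})\colon X_\tri(\bar r)\to\D^m\times\cW\times\A^1 \]
is finite, with image a Fredholm hypersurface. Every irreducible component of $X_\tri(\bar r)$ maps onto a Zariski open subset of a connected component of $\D^m\times\cW$, and contains a Zariski dense set of crystalline points.
\end{mainthm}

Breuil, Hellmann and Schraen \cite{BHS1,BHS2} relate the modularity lifting conjectures to the union $\wtl X_\tri(\bar r)$ of the components that contain a crystalline point with a regular triangulation. Theorem \ref{mainint} shows that $\wtl X_\tri(\bar r)=X_\tri(\bar r)$. To our knowledge, for $n\ge2$ the published results in this direction concern $n=2$ and $K=\Q_p$, where the $p$-adic local Langlands correspondence is available; see for instance \cite{LTXZ}. The local models of \cite{BHS3,CMQ} describe the trianguline variety near a given point, and do not control an entire component.

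The new ingredient is a compactness statement. Let $J_{\bar r}\subset R_{\bar r}$ be the radical ideal that defines the union of the special fibers of the $R_{\bar r}^\bk$, for $\bk\in\mathbf H$.

\begin{mainthm}[Theorems \ref{height} and \ref{tube}]\label{boundint}
For every affinoid $\Omega\subset\cW$ there is $c<1$ such that $|f(r)|\le c$ for every $f\in J_{\bar r}$ and every trianguline lift $r$ of $\bar r$ with weight in $\Omega$.
\end{mainthm}

Neither the slope nor the coefficient field of $r$ is bounded here. In particular a single $c$ works for the semistable lifts of all Hodge--Tate weights at once. By contrast, the bounds given by Breuil--Kisin modules depend on the weights, and the radius of overconvergence in \cite{Gao} depends on the dimension over $\Q_p$.

Now let $F$ be a totally real field, $G$ a split connected reductive group, and $\bar\rho\colon G_F\to G(\F)$ an odd representation satisfying the standing assumptions of Section \ref{secglobal}. The next theorem addresses Conti's question. It concerns representations $r\colon G\to\GL_N$ whose weights have multiplicity one, such as the symmetric powers of $\GL_2$, the standard representations of symplectic and orthogonal groups, and the $7$-dimensional representation of $G_2$.

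\begin{mainthm}[Theorem \ref{descent}]\label{descint}
Let $\cE$ be the eigenvariety of a definite unitary group in $N$ variables, satisfying the Taylor--Wiles hypotheses. Let $x\in\cE$ be the transfer along $r$ of a generic trianguline lift of $\bar\rho$. Then $x$ lies on an irreducible closed subspace of $\cE$, of the dimension of the weight space of $G$, in which the classical points that are transfers of $G$-valued representations are Zariski dense.
\end{mainthm}

Thus a Galois-theoretic description of the classical points in the image of a $p$-adic transfer extends to the generic non-classical ones. We take the $G$-valued triangulation as given; producing it from a triangulation of $r\circ\rho$ is the local problem considered in \cite{Con21}. Our last result, unlike the others, is conditional.

\begin{mainthm}[Theorem \ref{global}]\label{globint}
Assume that the crystalline deformation rings of $\bar\rho$ are finite over $\cO$, in the sense of condition \eqref{fin}. Then every strictly trianguline lift of $\bar\rho$ lies in a family that is finite over a Fredholm hypersurface and in which geometric representations with regular weights are Zariski dense.
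\end{mainthm}

Condition \eqref{fin} involves only finitely many crystalline Hodge types. It is the finiteness predicted by integral modularity, and it is open in general.

In Section \ref{secheight} we prove that trianguline representations have bounded height modulo $p$. We use the normalized traces of the Tate--Sen method \cite{CC,Col}. The point is that the normalized trace is a spectral projector for an element of $\Gamma$, and that the resolvent of a triangular operator is controlled by its diagonal. Section \ref{sectube} deduces Theorem \ref{boundint}. In Section \ref{secfam} we show that a bounded family of the expected dimension is finite over a Fredholm hypersurface in the sense of Coleman--Mazur \cite{CM}. Playing a finiteness statement against a lower bound for the dimension is the strategy of Khare--Wintenberger \cite{KW}. Sections \ref{seclocal} and \ref{secglobal} contain the applications.

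\subsection*{Notation and terminology.}
A $p$-adic field is a finite extension of $\Q_p$, and $v_p(p)=1$. For such a field $L$ we set $L_\infty=L(\mu_{p^\infty})$, $H_L=\mathrm{Gal}(\ovl L/L_\infty)$ and $\Gamma_L=G_L/H_L$, and we fix a uniformizer $\varpi_L$. The field $E$ contains the images of all embeddings $\tau$ of the base fields into $\ovl\Q_p$, and we enlarge it when needed. Points of rigid spaces, and triangulations, are taken over finite extensions of $E$.

We write $\cR(\delta)$ for the rank one $(\varphi,\Gamma)$-module over the Robba ring attached to $\delta\colon K^\times\to E^\times$ \cite[\S6.2]{KPX}. The \emph{algebraic} character $\prod_\tau\tau^{k_\tau}$ has $\tau$-weight $k_\tau$. The non-zero submodules of $\cR(\delta)$ are the $\cR(\delta\prod_\tau\tau^{k_\tau})$ with all $k_\tau\ge0$. If $\cR(\delta)$ embeds in an \'etale module, then $v_p(\delta(p))\ge0$. A \emph{Fredholm hypersurface} in $S\times\A^1$ is the zero locus of an entire series $1+\sum_{i\ge1}a_iz^i$ with $a_i\in\cO(S)$. For a Banach space $M$, we write $M\zz$ for the space of series $\sum_{k\in\Z}y_kz^k$ with $y_k\to0$ as $|k|\to\infty$, with the supremum norm.

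\section{Trianguline representations have bounded height}\label{secheight}

Fix $K$, $n$ and an integer $j\ge2$. In this section $E$ varies, and all constants depend only on $K$, $n$ and $j$.

\begin{defin}
A character $\delta\colon K^\times\to E^\times$ has \emph{level $j$} if $\delta(1+p^j\cO_K)\subset1+p^2\cO_E$. A representation is \emph{trianguline of level $j$} if it has a triangulation whose characters all have level $j$.
\end{defin}

The characters of level $j$ form a group that contains the algebraic and the unramified characters. The characters whose weight lies in a given affinoid have a common level.

Let $L/K$ be the abelian extension with norm group $\varpi_K^\Z(1+p^j\cO_K)$, and put $H=H_L$. Let $\wtl\bE=\mathbb C_p^\flat$, let $\varepsilon\in\wtl\bE$ be a compatible system of primitive $p$-power roots of unity, and put $\pi=[\varepsilon]-1$ and $\bar\pi=\varepsilon-1$. We normalize the valuation of $\wtl\bE$ by $\val(\bar\pi)=1$, and a superscript $+$ denotes a valuation ring. Let $\bE_L=k((\bar\pi_L))$ be the field of norms of $L_\infty$, and $L_0'$ the unramified extension of $\Q_p$ with residue field $k$.

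For large $l$, let $\gamma\in\Gamma_L$ be the element of cyclotomic character $1+p^l$. Then $\val(\gamma\bar\pi-\bar\pi)=p^l$. Hensel's lemma for the minimal polynomial of $\bar\pi_L$ over $k((\bar\pi))$ gives $\val(\gamma\bar\pi_L-\bar\pi_L)\ge p^l-O(1)$. We may therefore fix $l\ge2$ such that $\gamma$ acts trivially on $k$ and
\begin{equation}\label{gamma} \val(\gamma\bar\pi_L/\bar\pi_L-1)\ge a+1,\qquad\text{where }a=p^{l-1}+1. \end{equation}
For a finite $\F_p[G_K]$-module $W$, let $M(W)=(\bE_L^{\mathrm{sep}}\otimes W)^H$, with its actions of $\varphi$ and $G_K$.

\begin{defin}
A $G_K$-stable $\bE_L^+$-lattice $\fM\subset M(W)$ has \emph{height $\le h$} if
\[ \bar\pi^h\fM\subset\bE_L^+\cdot\varphi(\fM)\subset\fM\qquad\text{and}\qquad(\gamma^{p^h}-1)\fM\subset\bar\pi\fM. \]
We say that $W$ has height $\le h$ if such a lattice exists.
\end{defin}

\begin{thm}\label{height}
There is a constant $h$ with the following property. For every $E$, every $n$-dimensional $E$-representation $V$ of $G_K$ that is trianguline of level $j$, and every $G_K$-stable $\cO_E$-lattice $\Lambda\subset V$, the module $\Lambda/p\Lambda$ has height $\le h$.
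\end{thm}

The content of the theorem is that we reduce modulo $p$, while $E$ may be arbitrarily ramified.

\subsection{Reminders on period rings}
For $s>0$ put $\val_s(\sum p^i[x_i])=\min_i(\val(x_i)+si)$. For a compact interval $I\subset(0,\infty)$, let $\wtl\bB^I$ be the completion of $\mathbb W(\wtl\bE^+)[1/p,1/[\bar\pi]]$ for $\val_I=\min_{s\in I}\val_s$, where $\mathbb W$ denotes Witt vectors. Let $\bA^\dagger\subset\wtl\bA^\dagger\subset\mathbb W(\wtl\bE)$ be the usual rings of overconvergent elements. A subscript $L$ denotes $H$-invariants. On a tensor product with $E$ over $\Q_p$ we use the tensor product valuation, with $\val_s=s\,v_p$ on $E$. We need the following standard facts; see \cite{CC,Col,Ber02,Ber08,FF}.

\begin{enumerate}[label=(R\arabic*)]
\item For non-zero $f\in\wtl\bB^I$, the function $s\mapsto\val_s(f)$ is finite and concave on $I$. For $f\in\wtl\bA^\dagger$ with reduction $\bar f$, one has $\val_s(f)\to\val(\bar f)$ as $s\to\infty$, with equality for large $s$ if $\bar f\ne0$.
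\item There are $s_0$ and $c_L$ such that the following holds for $I\subset[s_0,\infty)$. The ring $\wtl\bB_L^I$ contains the ring $\bB_L^I$ of Laurent series over $L_0'$, in a lift $\pi_L$ of $\bar\pi_L$, that converge on the annulus given by $I$. The $\val_s$ are its Gauss valuations. Every $f\in\wtl\bB_L^I$ has a unique convergent expansion
\[ f=\sum_{\alpha\in\Z[1/p]\cap[0,1)}[\varepsilon]^\alpha f_\alpha,\qquad f_\alpha\in\bB_L^I,\qquad \big|\val_s(f)-\min_\alpha\val_s(f_\alpha)\big|\le c_L\quad(s\in I). \]
There are compatible expansions in $\wtl\bA_L^\dagger$ and $\wtl\bE_L$, with coefficients in $\bA_L^\dagger$ and $\bE_L$. The normalized trace $\pr(f)=f_0$ commutes with $\Gamma_L$.
\item A $(\varphi,\Gamma_L)$-module $D$ has models $D^I$ over $E\otimes\bB_L^I$ for $I$ in a half-line that depends on $D$. By transport under $\varphi^{-1}$, the modules $\wtl D^I=\wtl\bB_L^I\otimes D^I$ are defined for all $I$. They are exact in $D$ and compatible with shrinking $I$. If $D=D_{\mathrm{rig}}(V)$, then $\wtl D^I=(\wtl\bB^I\otimes V)^H$ and $\wtl\bB^I\otimes\wtl D^I=\wtl\bB^I\otimes V$. Finally, the functor $D^\dagger(\Lambda)=(\bA^\dagger\otimes\Lambda)^H$ is exact on lattices, and $(\wtl\bA^\dagger\otimes\Lambda)^H=\wtl\bA_L^\dagger\otimes D^\dagger(\Lambda)$.
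\end{enumerate}

A concave function on a half-line that is bounded below at infinity is non-decreasing. Hence (R1) gives
\begin{equation}\label{max} \val(\bar f)\ge\val_{s_0}(f)\quad\text{if $f\in\wtl\bA^\dagger$ extends to $\wtl\bB^I$ for all $I\subset[s_0,\infty)$.} \end{equation}
We take for $s_0$ an integer larger than $p^l$. For $s\ge s_0$ and $\beta\in\Z$ with $v_p(\beta)<l$, the element $(1+\pi)^\beta-1$ is then a unit of $\bB_L^I$ of valuation $p^{v_p(\beta)}$. After increasing $s_0$, we obtain from \eqref{gamma} that $\val_s(\gamma\pi_L/\pi_L-1)\ge a+1$ for $s\geq s_0$, hence
\begin{equation}\label{small} \val_s((\gamma-1)f)\ge\val_s(f)+a+1\qquad(f\in E\otimes\bB_L^I,\ s\in I\subset[s_0,\infty)). \end{equation}

\subsection{The case of rank one}

\begin{lemma}\label{basis}
After increasing $s_0$, the following holds for every $E$ and every $\delta$ of level $j$. The restriction $D$ of $\cR(\delta)$ to $L$ has a basis $e$ that is also a basis of $\wtl D^I$ for all $I\subset[s_0,\infty)$, and $\gamma(e)=c_\delta e$ with $c_\delta\in E\otimes\bB_L^I$ and $\val_s(c_\delta-1)\ge s$ for $s\in I$.
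\end{lemma}

\begin{proof}
The module attached to an unramified character has a $\Gamma$-invariant basis on which $\varphi$ acts by a constant. We may thus assume that $\delta(\varpi_K)=1$, so that $\delta$ is a Galois character with $\delta(G_L)\subset1+p^2\cO_E$. Fix a basis $(\ell_i)$ of $\Hom(G_L,\Z_p)$. Then $\delta|_{G_L}=\exp(p^2\sum y_i\ell_i)$ with $y_i\in\cO_E$.

Applying (R3) to the extension of $\Z_p$ by itself defined by $\ell_i$, we find $z_i\in\bA^\dagger$ with $\sigma(z_i)=z_i-\ell_i(\sigma)$ for $\sigma\in H$. If $\wtl\gamma\in G_L$ lifts $\gamma$, then $b_i=\wtl\gamma(z_i)-z_i+\ell_i(\wtl\gamma)$ lies in $\bA_L^\dagger$. These elements do not depend on $\delta$. Increase $s_0$ so that they are defined on $[s_0,\infty)$ and that $\val_s(pz_i)$ and $\val_s(pb_i)$ are positive there. We can then take $e=\exp(p^2\sum y_iz_i)\otimes1$ and $c_\delta=\exp(p^2\sum y_ib_i)$.
\end{proof}

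From now on $s_0$ is fixed, all intervals lie in $[s_0,\infty)$, and $I_0=[s_0,s_0]$. We assume that $E$ contains $L_0'$. The operator we study is
\[ w=\pi^{-a}(\gamma-1). \]

We also need to work over a field. The ring $E\otimes\wtl\bB^{I_0}$ is a product indexed by the embeddings of the maximal unramified subfield of $E$. On each factor, $\val_{s_0}$ is a Gauss valuation on ramified Witt vectors, so it is multiplicative \cite[\S1.4]{FF}. The group $H$ permutes the factors isometrically, and its orbits correspond to the factors of $E\otimes L_0'$. Hence $\val_{s_0}$ is multiplicative on each of the corresponding factors of $E\otimes\wtl\bB_L^{I_0}$, and these factors are stable under $\gamma$.

Fix one of them. Let $\wtl\cH$ be its completed fraction field, and $\cH$ that of the corresponding factor of $E\otimes\bB_L^{I_0}$. By clearing denominators, \eqref{small} holds on $\cH$, and the inequality in (R2) holds for $f_\alpha\in\cH$. The closed $\cH$-span of the $[\varepsilon]^\alpha$ is the closure of a union of finite field extensions of $\cH$, so it is a complete field and equals $\wtl\cH$.

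Let $(\cB,\wtl\cB)$ be either $(E\otimes\bB_L^I,E\otimes\wtl\bB_L^I)$ or $(\cH,\wtl\cH)$. On $\wtl\cB e$ let $\val'(fe)$ be the minimum of the valuations of the $f_\alpha$, and put $\cB'=\ker(\pr)$.

\begin{lemma}\label{hyper}
The operator $w$ preserves the decomposition $\wtl\cB e=\cB e\oplus\cB'e$. On $\cB e$ it raises $\val'$ by at least $1$. On $\cB'e$ it is bijective, and $w^{-1}$ raises $\val'$ by at least $1$. Consequently $1-zw$ is bijective on $\wtl\cB e\zz$, and its inverse does not lower $\val'$.
\end{lemma}

\begin{proof}
By \eqref{small} and Lemma \ref{basis}, $\gamma-1$ raises valuations on $\cB e$ by at least $a+1$. This gives the statement on $\cB e$. Moreover $\gamma$ is an isometry for $\val'$.

For $i\ge1$, let $\cB_i$ be the span of the $[\varepsilon]^\alpha$ with $v_p(\alpha)=-i$. Then $\cB_ie$ is $\gamma$-stable. Put $q=p^{\max(i-l,0)}$. For such an $\alpha$, the integer $\beta=\alpha((1+p^l)^q-1)$ satisfies $v_p(\beta)=\max(l-i,0)\le l-1$. For $y\in\cB e$ we have
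\[ (\gamma^q-1)([\varepsilon]^\alpha y)=[\varepsilon]^\alpha\Big(\big((1+\pi)^\beta-1\big)y+(1+\pi)^\beta(\gamma^q-1)y\Big). \]
The first term is multiplication by a unit of valuation at most $a-1$, and the second raises valuations by at least $a+1$. So $\gamma^q-1$ is bijective on $\cB_ie$, and its inverse lowers $\val'$ by at most $a-1$. The same holds for $(\gamma-1)^{-1}=(1+\dots+\gamma^{q-1})(\gamma^q-1)^{-1}$. The bound is independent of $i$, which gives the statement on $\cB'e$.

The inverse of $1-zw$ is $\sum_{k\ge0}z^kw^k$ on the first summand and $-\sum_{k\ge1}z^{-k}w^{-k}$ on the second.
\end{proof}

\subsection{Bounding the normalized trace}
Let $V$ and $\Lambda$ be as in Theorem \ref{height}. A lattice of height $\le h$ in $M(W)$ induces one in $M(W')$ for $W'\subset W$, by intersection, because $\varphi$ is flat. We may therefore enlarge $E$ and assume that the triangulation is defined over it. Put $D=D_{\mathrm{rig}}(V|_{G_L})$. An $\cO_E$-basis of $\Lambda$ identifies $\wtl\bB^{I_0}\otimes V$ with $(E\otimes\wtl\bB^{I_0})^n$. This gives a $G_L$-invariant valuation $\val_{s_0}$ on this space, hence on $\wtl D^{I_0}$. We still write $\pr$ for $\pr\otimes1$.

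\begin{prop}\label{trace}
Put $c_0=n(2c_L+a+1)$. Let $x\in(\mathbb W(\wtl\bE^+)\otimes\Lambda)^H$ and $k\ge0$. Then $w^k\pr(x)\in D^\dagger(\Lambda)$ extends to $\wtl D^I$ for all $I\subset[s_0,\infty)$, and $\val_{s_0}(w^k\pr(x))\ge-c_0$.
\end{prop}

\begin{proof}
The triangulation gives a $w$-stable filtration of $\wtl D^I$, which is split as a filtration of Banach modules. By Lemmas \ref{basis} and \ref{hyper}, $1-zw$ is bijective on the graded pieces of $\wtl D^I\zz$, hence on $\wtl D^I\zz$. Let $y=\sum y_kz^k$ be the solution of $(1-zw)y=x$. By uniqueness, the solutions for different $I$ are compatible.

If $I$ lies far enough to the right, then $\wtl D^I=D^I\oplus\ker(\pr)$, compatibly with $w$ and with the filtration. The same d\'evissage shows that $1-zw$ is bijective on the series in $D^I\zz$ supported in degrees $\ge0$. It also shows that $1-zw$ maps the series in $\ker(\pr)\zz$ supported in degrees $<0$ bijectively onto those supported in degrees $\le0$. Hence $y_k=w^k\pr(x)$ for $k\ge0$ on such an $I$, and $y_k$ is the required extension.

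It remains to estimate $y$ at $s_0$, one factor at a time. Put $P=\wtl\cH\otimes\wtl D^{I_0}$. By (R3), $\val_{s_0}$ defines a $\gamma$-invariant norm on this $n$-dimensional $\wtl\cH$-vector space. In particular $1-zw$ lowers valuations on $P\zz$ by at most $a$. Let $(P_i)$ be the flag given by the triangulation. Since $P_i/P_{i-1}$ is a line, its quotient valuation has the form $fe\mapsto\val_{s_0}(f)+t_i$. We have no control on the number $t_i$, but it does not affect operator norms. So by Lemma \ref{hyper} and (R2), the inverse of $1-zw$ on $(P_i/P_{i-1})\zz$ lowers valuations by at most $2c_L$.

We prove by induction on $i$ that every $u\in P_i\zz$ satisfies
\[ \val_{s_0}(u)\ge\val_{s_0}((1-zw)u)-i(2c_L+a+1). \]
Put $t=\val_{s_0}((1-zw)u)$. The image of $u$ in $(P_i/P_{i-1})\zz$ has valuation at least $t-2c_L$, so it has a lift $u'$ of valuation at least $t-2c_L-1$. Then $u-u'$ lies in $P_{i-1}\zz$, and $(1-zw)(u-u')$ has valuation at least $t-2c_L-1-a$. The inductive hypothesis for $u-u'$ gives the inequality for $u$. We conclude by taking $i=n$ and $u=y$, since $\val_{s_0}(x)\ge0$.
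\end{proof}

\subsection{Proof of Theorem \ref{height}}
Put $W=\Lambda/p\Lambda$, $M=M(W)$, $\wtl M^+=(\wtl\bE^+\otimes W)^H$ and $\fM=M\cap\wtl M^+$. Then $\fM$ is a lattice in $M$, stable under $\varphi$ and $G_K$.

Let $\wtl\fm$ be the maximal ideal of $\wtl\bE^+$. Since $\wtl\bE_L$ is perfect, almost \'etale descent gives $H^1(H,\wtl\fm\otimes W)=0$. By successive approximation, every $\bar x\in\bar\pi\wtl M^+$ therefore lifts to an element $x$ of $(\mathbb W(\wtl\fm)\otimes\Lambda)^H$. By Proposition \ref{trace}, the coordinates of $w^k\pr(x)$ in a $\Z_p$-basis of $\Lambda$ have $\val_{s_0}\ge-c_0-s_0$. Fix an integer $c\ge c_0+s_0$. Then \eqref{max} gives
\begin{equation}\label{modp} w^k\pr(\bar\pi\wtl M^+)\subset\bar\pi^{-c}\fM\qquad\text{for all }k\ge0. \end{equation}

Take $k=0$. The expansion $\bar x=\sum_\alpha\varepsilon^\alpha\pr(\varepsilon^{-\alpha}\bar x)$ shows that $\bar\pi^{c+1}\wtl M^+\subset\wtl\bE_L^+\cdot\fM$. Since $\varphi$ is bijective on $\wtl M^+$, we obtain
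\[ \bar\pi^{p(c+1)}\fM\subset M\cap\wtl\bE_L^+\cdot\varphi(\fM)=\bE_L^+\cdot\varphi(\fM). \]

Next let $\fN$ be the $\bE_L^+$-span of the $w^k(\bar\pi\fM)$, for $k\ge0$. By \eqref{modp}, $\bar\pi\fM\subset\fN\subset\bar\pi^{-c}\fM$. For $f\in\bE_L$ and $y\in M$ we have $w(fy)=\gamma(f)w(y)+w(f)y$ and $\val(w(f))\geq\val(f)$. Hence each $\bar\pi^i\fN$ is $w$-stable, that is, $(\gamma-1)\bar\pi^i\fN\subset\bar\pi^{i+a}\fN$. It follows that
\[ (\gamma^{p^h}-1)\fM=(\gamma-1)^{p^h}\fM\subset\bar\pi^{ap^h-1-c}\fM. \]
So $\fM$ has height $\le h$ for $h=p(c+1)$. \qed

\section{Application to local deformation rings}\label{sectube}

We keep $L$, $\gamma$ and $h$ as in Section \ref{secheight}. The passage to the limit below is modeled on the usual arguments for torsion representations of finite height, as in \cite{Liu,Kis08}.

\begin{lemma}\label{stable}
The modules of height $\le h$ are stable under finite direct sums and subquotients. For such a module $W$, every chain of lattices of height $\le h$ in $M(W)$ is finite. There is a largest one, $\fM(W)$, and it is functorial in $W$.
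\end{lemma}

\begin{proof}
For the first statement, take direct sums, intersections and images of lattices. For a lattice $\fM$ of height $\le h$, the length $\ell(\fM)$ of $\fM/\bE_L^+\varphi(\fM)$ is bounded in terms of $h$ and $W$. If $\fM'\subset\fM$, then $\ell(\fM')=\ell(\fM)+(p-1)\,\mathrm{length}(\fM/\fM')$. So chains are finite. The sum of two lattices of height $\le h$ is again one, so there is a largest. For $f\colon W\to W'$, the lattice $\fM(W')+f(\fM(W))$ has height $\le h$, hence equals $\fM(W')$.
\end{proof}

We use the following from \cite[Theorems 1.2.1 and 1.2.4, Proposition 4.8.10]{EG}. There is a formal algebraic stack $\cX$ over $\cO$ whose points in a discrete $\F$-algebra $A$ are the projective \'etale $(\varphi,\Gamma)$-modules of rank $n$ for $K$ with coefficients in $A$. Its reduced substack $\cX_{\mathrm{red}}$ is of finite type over $\F$. For every $\bk$ there is a closed substack $\cX^\bk$ that contains the reductions of the crystalline representations of type $\bk$, and whose pullback to $\mathrm{Spf}\,R_{\bar r}$ is $\mathrm{Spf}\,R_{\bar r}^\bk$. By Theorem \ref{known}(ii), the $\cX^\bk$ with $\bk\in\mathbf H$ cover $\cX_{\mathrm{red}}$.

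\begin{lemma}\label{arc}
Let $\F'/\F$ be finite, $A=\F'[[u]]$, and $\xi\colon R_{\bar r}\to A$ a local homomorphism of $\cO$-algebras. If the $G_K$-modules $W_i=(A/u^i)^n$ all have height $\le h$, then $\xi(J_{\bar r})=0$.
\end{lemma}

\begin{proof}
Let $\fM=\varprojlim\fM(W_i)$. It is a compact, $u$-torsion free module over $(A\otimes k)[[\bar\pi_L]]$. By Lemma \ref{stable}, the images of the $\fM(W_i)$ in $M(W_1)$ stabilize at a lattice $\fM'$, and $\fM\to\fM'$ is surjective by compactness. The injection $u\colon W_i\to W_{i+1}$ pulls $\fM(W_{i+1})$ back to a lattice of height $\le h$, which lies in $\fM(W_i)$. So the kernel of $\fM\to\fM'$ is $u\fM$. Now $\fM'$ is free of rank $n$ over $\F'\otimes\bE_L^+$. Hence $\fM$ is free of rank $n$ over $(A\otimes k)[[\bar\pi_L]]$, and $\fM[1/\bar\pi]/u^i=M(W_i)$.

The conditions defining height $\le h$ pass to the limit by compactness. The first shows that $\fM[1/\bar\pi]$ is an \'etale $\varphi$-module. The second shows that $\gamma^{p^{h+i}}$ acts trivially on $\fM/\bar\pi^{p^i}$, so the Galois action is continuous when $A$ is given the discrete topology. By finite \'etale descent from $\bE_L$ to the field of norms of the cyclotomic $\Z_p$-extension of $K$, we obtain a morphism $\mathrm{Spec}\,A\to\cX$ that induces the $W_i$.

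As $A$ is a domain, this morphism factors through $\cX_{\mathrm{red}}$, and then through some $\cX^\bk$ with $\bk\in\mathbf H$. So $\xi$ factors through the special fiber of $R_{\bar r}^\bk$. Since $A$ is reduced, $\xi(J_{\bar r})=0$.
\end{proof}

\begin{thm}\label{tube}
For every $j\geq2$ there is $c<1$ such that $|f(x)|\le c$ for all $f\in J_{\bar r}$ and all points $x$ of $(\mathrm{Spf}\,R_{\bar r})^{\mathrm{rig}}$ that are trianguline of level $j$.
\end{thm}

\begin{proof}
For such an $x$, with residue field $E_x$, let $I_x$ be the kernel of $R_{\bar r}\to\cO_{E_x}/p$. Let $I$ be the intersection of the $I_x$. By compactness, an open ideal $I'\supset I$ contains a finite intersection of the $I_x$. So $(R_{\bar r}/I')^n$ has height $\le h$, by Theorem \ref{height} and Lemma \ref{stable}. Therefore Lemma \ref{arc} applies to every local homomorphism $R_{\bar r}/I\to\F'[[u]]$.

The ring $R_{\bar r}/I$ is a complete local Noetherian $\F_p$-algebra. Its nilradical is the intersection of its primes of dimension at most one, and its one-dimensional integral quotients embed in rings $\F'[[u]]$. Hence $J_{\bar r}^t\subset I$ for some $t$, and we can take $c=|p|^{1/t}$.
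\end{proof}

\section{Families of $G$-trianguline representations}\label{secfam}

Let $G$ be a split connected reductive group over $\cO$, with Borel subgroup $B$, maximal torus $T\subset B$ and $T^\der=T\cap G^\der$. A representation $\rho\colon G_K\to G(E)$ gives a $G$-torsor over the Robba ring, with actions of $\varphi$ and $\Gamma$. A \emph{triangulation} of $\rho$ is a stable reduction of this torsor to $B$; see \cite{Con21,CMQ}, which follow de Daruvar. Its \emph{parameter} $\delta\colon K^\times\to T(E)$ classifies the associated $T$-torsor.

Let $R$ be a complete local Noetherian $\cO$-algebra with residue field $\F$, and let $X$ be its rigid generic fiber. Suppose given finitely many $p$-adic fields $K_v$ and representations $\rho_v\colon G_{K_v}\to G(R)$. Let $\cT$ be the space of tuples $\delta=(\delta_v\colon K_v^\times\to T)_v$, and $\cW$ the space of their restrictions to the units, called \emph{weights}.

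We also allow a variant with \emph{fixed multiplier}. There the projections of the $\rho_v$ to $G/G^\der$ are constant de Rham characters, and $\cT$ and $\cW$ are replaced by the subspaces of characters that lift them. In both cases $\cW$ is a finite union of open polydiscs, and the locally algebraic weights are Zariski dense in it. If the multiplier is not fixed, the algebraic weights are already Zariski dense.

We call $(x,\delta)\in X\times\cT$ a \emph{trianguline pair} if each $\rho_{v,x}$ has a triangulation of parameter $\delta_v$. Let $\cZ$ be the Zariski closure of these pairs. Let $2\varrho$ be the sum of the positive roots, put $U(\delta)=\prod_v2\varrho(\delta_v(p))$, and call $v_p(U(\delta))$ the \emph{slope}.

\subsection{Limits of triangulations}
We use Drinfeld's compactification, which appears in this context in \cite{EGH}.

\begin{lemma}\label{drinfeld}
There are a projective morphism $\wtl\cZ\to X\times\cT$ and a Zariski open subspace $\wtl\cZ^\circ\subset\wtl\cZ$ with the following properties.
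\begin{enumerate}
\item For a finite local $E$-algebra $A$, the $A$-points of $\wtl\cZ^\circ$ above $(x,\delta)$ are the tuples of triangulations of the $\rho_{v,x}$ of parameters $\delta_v$.
\item Suppose that $(x,\delta)$ is in the image of $\wtl\cZ$, as is the case for every point of $\cZ$. Then $\rho_{v,x}$ has a triangulation of parameter $\delta_v\prod_\tau(\kappa_\tau\circ\tau)^{-1}$, where the $\kappa_\tau$ are cocharacters of $T$ such that, for all dominant weights $\lambda$,
\begin{equation}\label{slope} \langle\lambda,\kappa_\tau\rangle\ge0\qquad\text{and}\qquad\sum_\tau\langle\lambda,\kappa_\tau\rangle\le v_p(\lambda\delta_v(p)). \end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ run over a finite set of generators of the monoid of dominant weights, and let $V_\lambda$ be the corresponding irreducible representations. The flag variety is cut out in $\prod_\lambda\mathbb P(V_\lambda)$ by finitely many $G$-equivariant multihomogeneous maps, the Pl\"ucker relations.

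The cohomology of a family of $(\varphi,\Gamma)$-modules is computed by a perfect complex in degrees $[0,2]$, compatibly with base change \cite[Theorems 4.4.3 and 4.4.5]{KPX}. So the non-zero maps $\cR(\lambda\delta_v)\to D_{\mathrm{rig}}(V_\lambda\circ\rho_v)$, up to scalars, are represented by the projectivization of a coherent sheaf on $X\times\cT$. For the same reason, the Pl\"ucker relations define a closed subspace $\wtl\cZ$ of the product of these spaces over $v$ and $\lambda$.

A map fails to be saturated exactly when it extends to $\cR(\lambda\delta_v\cdot\tau^{-1})$ for some $\tau$. This locus is the image of a projective morphism, so it is closed. Let $\wtl\cZ^\circ$ be the complement of these loci. Saturated maps satisfying the Pl\"ucker relations are the same as stable sections of the flag bundle with parameter $\delta_v$. This proves (i).

At any point of $\wtl\cZ$, the saturations of the images still satisfy the Pl\"ucker relations, so they define a triangulation of some parameter $\delta_v'$. Each $\cR(\lambda\delta_v)$ is a submodule of $\cR(\lambda\delta'_v)$. This gives the $\kappa_\tau$ and the first inequality. The second says that $v_p(\lambda\delta_v'(p))\ge0$, and holds because $\cR(\lambda\delta_v')$ embeds in an \'etale module.
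\end{proof}

By \eqref{slope}, the slope is non-negative on $\cZ$. For a dominant $\lambda$, the weight $2i\varrho-\lambda$ is dominant for large $i$. Hence \emph{if the slope is bounded on a subset of $\cZ$, then the $\delta_v(\varpi_{K_v})$ stay in a bounded subset of $T$}.

\begin{lemma}\label{smallslope}
For every $b$ there is $C$ with the following property. Let $(x,\delta)\in\cZ$ have slope at most $b$ and locally algebraic weight, with $\langle\alpha,\wt_\tau\delta_v\rangle\ge C$ for all $v$, $\tau$ and simple roots $\alpha$. Then $(x,\delta)$ is a trianguline pair and the $\rho_{v,x}$ are de Rham. They are crystalline if the weight is algebraic.
\end{lemma}

\begin{proof}
Put $\mu_\tau=\wt_\tau\delta_v$ and $(\mu,\mu')=\sum_\alpha\langle\alpha,\mu\rangle\langle\alpha,\mu'\rangle$, the sum being over all roots. The trace of the square of the $\tau$-Sen operator of the adjoint representation equals $(\mu_\tau,\mu_\tau)$ at trianguline pairs, hence on all of $\cZ$. By Lemma \ref{drinfeld}(ii) it also equals $(\mu_\tau-\kappa_\tau,\mu_\tau-\kappa_\tau)$. So $2(\mu_\tau,\kappa_\tau)=(\kappa_\tau,\kappa_\tau)$. By \eqref{slope}, $\kappa_\tau$ is a non-negative combination of simple coroots, and it lies in a finite set that depends only on $b$. For large $C$ this forces $\kappa_\tau=0$, so $(x,\delta)$ is a trianguline pair.

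Fix $\tau$, and filter a representation of $G$ by the sums of the weight spaces with $\langle\chi,\mu_\tau\rangle\ge i$. This filtration is $B$-stable, and $B$ acts on its graded pieces through $T$. So the $\tau$-part of the associated $\bB_{\mathrm{dR}}^+$-representation is a successive extension of sums of copies of $t^i\bB_{\mathrm{dR}}^+$, with the larger $i$ in the subobjects. These extensions split, since the Galois cohomology of $t^i\bB_{\mathrm{dR}}^+$ vanishes for $i>0$. Hence $\rho_{v,x}$ is de Rham.

If the weight is algebraic, the characters in the triangulation are crystalline. The inertia action on $D_{\mathrm{pst}}$ is then finite and unipotent, so $\rho_{v,x}$ is semistable. The Frobenius eigenvalues on the adjoint representation are $1$ and the numbers $\alpha\delta_v(\varpi_{K_v})\prod_\tau\tau(\varpi_{K_v})^{-\langle\alpha,\mu_\tau\rangle}$, for $\alpha$ a root. For large $C$ none of them is $q_v^{\pm1}$, where $q_v$ is the residue cardinality. So the monodromy operator vanishes.
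\end{proof}

\subsection{Bounded families}
Let $g_1,\dots,g_m\in\fm_R$, where $m\ge0$ is arbitrary for now. They define $g\colon X\to\D^m$.

\begin{prop}\label{fredholm}
Let $Y\subset\cZ$ be a reduced closed subspace. Assume that:
\begin{enumerate}[label=(\alph*)]
\item for every affinoid $\Omega\subset\D^m\times\cT$ there is $c<1$ such that $|f(x)|\le c$ for all $f\in\fm_R$ and all $(x,\delta)\in Y$ with $(g(x),\delta)\in\Omega$;
\item every irreducible component of $Y$ has dimension at least $m+\dim\cW$.
\end{enumerate}
Then:
\begin{enumerate}
\item The map $(g,\mathrm{weight},U^{-1})\colon Y\to\D^m\times\cW\times\A^1$ is finite, its image is a Fredholm hypersurface, and equality holds in (b).
\item Every irreducible component $Y_1$ of $Y$ maps onto a Zariski open subset of a connected component of $\D^m\times\cW$.
\item Let $\Phi$ be a finite subset of the root lattice on which some cocharacter is positive. Then $Y_1$ has a non-empty affinoid open subspace in which, for every $C$, the points of locally algebraic weight with $\langle\alpha,\wt_\tau\delta_v\rangle\ge C$ for all $\alpha\in\Phi$, $v$, $\tau$ are Zariski dense. If the multiplier is not fixed, we may require the weights to be algebraic.
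\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathrm{Sp}\,A$ be an affinoid open subspace of the target. On its preimage $Y_A$, the weight and the slope are bounded, so $(g(x),\delta)$ stays in an affinoid. Generators of $\fm_R$, together with affine coordinates of the $\delta_v(\varpi_{K_v})\in T$, embed $Y_A$ as a closed subspace of $\mathrm{Sp}\,A\times\D^{i}\times\A^{i'}$. By (a), it lies over a closed polydisc that is strictly contained in a larger closed polydisc of $\D^i\times\A^{i'}$. So $Y_A$ is affinoid and proper over $\mathrm{Sp}\,A$, hence finite over it.

The image of $Y$ is therefore closed, and it is contained in $\{|z|\ge1\}$ because the slope is non-negative. Its dimension is thus at most $m+\dim\cW$, and by (b) it is a hypersurface. Now (i) and (ii) follow from Lemma \ref{app}, applied to the images of $Y$ and $Y_1$.

By (ii), $Y_1$ has a point $y$ whose weight $\omega$ is locally algebraic, or algebraic if the multiplier is not fixed. By (i) and Lemma \ref{app}, $y$ has an affinoid neighborhood $Y'\subset Y_1$ that is finite over a product $S'\times\cW'\subset\D^m\times\cW$ of small polydiscs. By dimension, every irreducible component of $Y'$ surjects onto $S'\times\cW'$. So the preimage of a Zariski dense subset of $\cW'$ is Zariski dense in $Y'$.

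Consider the weights $\omega\prod_{v,\tau}(\mu_\tau\circ\tau)$ in $\cW'$ that satisfy the inequalities of (iii). Here the $\mu_\tau$ are cocharacters of $T$, or of $T^\der$ if the multiplier is fixed. The tuples $(\mu_\tau)$ that occur are $p$-adically dense in an open subgroup of the completed cocharacter lattice. Hence these weights are Zariski dense in $\cW'$.
\end{proof}

\section{The trianguline variety}\label{seclocal}

Take $G=\GL_n$ and $R=R_{\bar r}$, with the single field $K$ and no fixed multiplier. A parameter $\delta=(\delta_1,\dots,\delta_n)$ is \emph{regular} if no $\delta_i/\delta_{i'}$ with $i\ne i'$ has the form $\prod\tau^{-k_\tau}$ or $|\cdot|_K\prod\tau^{k_\tau+1}$ with all $k_\tau\ge0$. This is a Zariski open condition. Let $X_\tri(\bar r)\subset\cZ$ be the Zariski closure of the trianguline pairs with regular parameter. By \cite[Th\'eor\`eme 2.6]{BHS1}, these pairs form a smooth Zariski open subspace, and $X_\tri(\bar r)$ is equidimensional of dimension $n^2+[K:\Q_p]n(n+1)/2$. With $m$ as in the introduction, this number is $m+\dim\cW$.

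By Theorem \ref{known}(i), $\dim R_{\bar r}/J_{\bar r}\le m$. Choose $g_1,\dots,g_m$ in the maximal ideal such that $R_{\bar r}/(J_{\bar r},g_1,\dots,g_m)$ is Artinian.

\begin{thm}\label{local}
The conclusions of Proposition \ref{fredholm} hold for $Y=X_\tri(\bar r)$. The trianguline pairs $(r,\delta)$ with $r$ crystalline and $\delta$ regular of strictly dominant weight are Zariski dense in every irreducible component.
\end{thm}

\begin{proof}
Condition (b) was recalled above. For $\Omega$ as in (a), the characters $\delta_i$ have a common level $j$, and the $|g_i(x)|$ are bounded away from $1$. By Lemma \ref{drinfeld}(ii), every point of $Y$ above $\Omega$ has a triangulation whose characters differ from the $\delta_i$ by algebraic characters. So it is trianguline of level $j$. By Theorem \ref{tube}, the elements of $J_{\bar r}$ are uniformly bounded away from $1$ at these points. A power of the maximal ideal lies in $(J_{\bar r},g_1,\dots,g_m)$, so (a) holds.

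The last statement follows from Proposition \ref{fredholm}(iii), with $\Phi$ the set of simple roots, and from Lemma \ref{smallslope}. Indeed the slope is bounded on an affinoid, and the regular locus is Zariski open and dense.
\end{proof}

\section{Global trianguline representations}\label{secglobal}

Let $F$ be a totally real field of degree $d$, and $S$ a finite set of finite places containing the set $S_p$ of places above $p$. Let $\fg\supset\fb\supset\mathfrak n$ be the Lie algebras of $G^\der$, of $B\cap G^\der$ and of its unipotent radical. Fix $\bar\rho\colon G_{F,S}\to G(\F)$, and a de Rham lift $\nu\colon G_{F,S}\to(G/G^\der)(\cO)$ of its multiplier. Throughout this section we assume that:
\begin{itemize}
\item $p$ is odd and prime to the order of the center of $G^\der$;
\item $H^0(G_{F(\zeta_p)},\fg_\F)=0$;
\item $\bar\rho$ is \emph{odd}: the fixed space of every complex conjugation on $\fg_\F$ has dimension $\dim\mathfrak n$.
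\end{itemize}
Let $R$ be the universal ring for the deformations of $\bar\rho$ with multiplier $\nu$. We apply Section \ref{secfam} to the places in $S_p$, with fixed multiplier, so that $\dim\cW=d\dim T^\der$.

We call a point of $\wtl\cZ^\circ$ \emph{isolated} if it is isolated in its fiber over $X\times\cT$. This is a Zariski open condition. It holds if the triangulations are \emph{strict}, that is, the only ones over $\ovl\Q_p$ with their parameters. Let $\cY\subset\cZ$ be the Zariski closure of the image of the isolated points.

\subsection{A lower bound for the dimension}
The following count is of a standard kind; compare \cite{Che} for unitary groups.

\begin{lemma}\label{dim}
Every irreducible component of $\cY$ has dimension at least $\dim\cW$.
\end{lemma}

\begin{proof}
Each component of $\cY$ is the image of a component of $\wtl\cZ$ that meets the isolated locus, under a generically finite map. So it is enough to show that $\wtl\cZ^\circ$ has dimension at least $\dim\cW$ at each of its points $y$. Extend scalars so that $y$ is rational, and let $\rho$ be the underlying representation. We consider deformations of $\rho$ to finite local $E$-algebras, always with multiplier $\nu$.

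For $v\in S_p$, let $A_v$ pro-represent the lifts of $\rho|_{G_{F_v}}$. Let $A_v^\tri$ pro-represent the lifts together with a lift of the triangulation; it exists by Lemma \ref{drinfeld}(i). A deformation of an \'etale module is \'etale. So $A_v^\tri$ classifies the deformations of the $B$-$(\varphi,\Gamma)$-module given by $y$, together with a framing of the associated Galois representation. Write $\fb_y$ for the adjoint $(\varphi,\Gamma)$-module, of rank $\dim\fb$. The tangent space of $A_v^\tri$ has dimension $\dim\fg+h^1(\fb_y)-h^0(\fb_y)$, and the obstructions lie in $H^2(\fb_y)$. The Euler characteristic formula \cite[Theorem 4.4.5]{KPX} gives
\[ \dim A_v^\tri\ge\dim\fg+[F_v:\Q_p]\dim\fb. \]

Let $A$ pro-represent the global deformations of $\rho$ with a framing at each $v\in S_p$. It is a power series ring in $|S_p|\dim\fg$ variables over the completed local ring of $X$ at $\rho$. By the presentation argument of B\"ockle and Kisin \cite[\S4.1]{Kis07},
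\[ A\cong\big(\widehat{\textstyle\bigotimes}_{v\in S_p}A_v\big)[[x_1,\dots,x_i]]/(f_1,\dots,f_{i'}). \]
Here $i$ is the dimension of the kernel of the restriction map on tangent spaces. The number $i'$ is at most the dimension of its cokernel, plus that of the kernel of $H^2(G_{F,S},\fg)\to\bigoplus_{v\in S_p}H^2(G_{F_v},\fg)$. The latter map is surjective by Poitou--Tate duality, because $H^0(G_{F,S},\fg(1))=0$. The global and local Euler characteristic formulas and the oddness of $\rho$ now give
\[ i-i'\ge\big(|S_p|\dim\fg+d\dim\fg-d\dim\mathfrak n\big)-\big(|S_p|+d\big)\dim\fg=-d\dim\mathfrak n. \]
The base change of $A$ to $\widehat\bigotimes A_v^\tri$ therefore has dimension at least $|S_p|\dim\fg+d(\dim\fb-\dim\mathfrak n)$. It is a power series ring in $|S_p|\dim\fg$ variables over the completed local ring of $\wtl\cZ^\circ$ at $y$, and the lemma follows.
\end{proof}

\subsection{The overconvergent Fontaine--Mazur conjecture}
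Choose a faithful representation $r\colon G\to\GL_N$ over $\cO$, and put $\bar r_v=r\circ\bar\rho|_{G_{F_v}}$. For a tuple $\bk=(\bk_v)_{v\in S_p}$ of Hodge types, let $R^\bk$ be the largest quotient of $R$ on which each map $R_{\bar r_v}\to R$ factors through $R_{\bar r_v}^{\bk_v}$. Consider the condition
\begin{equation}\label{fin}\tag{fin}
R^\bk\text{ is finite over $\cO$ whenever each $\bk_v$ lies in the finite set of Theorem \ref{known}(ii).}
\end{equation}

\begin{thm}\label{global}
Assume \eqref{fin}. Then the conclusions of Proposition \ref{fredholm} hold for $Y=\cY$ and $m=0$. The trianguline pairs $(\rho,\delta)$ with $\rho$ de Rham above $p$ and $\delta$ locally algebraic of strictly dominant weight are Zariski dense in $\cY$.
\end{thm}

\begin{proof}
The zero locus of $\sum_vJ_{\bar r_v}R$ is the union of the special fibers of the rings $R^\bk$ in \eqref{fin}. So this ideal contains a power of $\fm_R$. Above an affinoid of $\cT$, the representations $r\circ\rho|_{G_{F_v}}$ at the points of $\cY$ are trianguline of a common level, by Lemma \ref{drinfeld}(ii). Hence Theorem \ref{tube} gives condition (a) of Proposition \ref{fredholm}. Condition (b) is Lemma \ref{dim}. The last statement follows from Proposition \ref{fredholm}(iii) and Lemma \ref{smallslope}.
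\end{proof}

\begin{rem}
The Fontaine--Mazur--Langlands conjecture predicts that the de Rham pairs in Theorem \ref{global} are classical points of an eigenvariety for the dual group of $G$. The image of such an eigenvariety in $X\times\cT$ is closed. Under \eqref{fin} it then contains $\cY$, hence every strictly trianguline pair.
\end{rem}

\subsection{The image of a $p$-adic transfer}
We no longer assume \eqref{fin}. Let $r\colon G\to\GL_N$ now be a representation over $\cO$ with the following two properties:
\begin{itemize}
\item the trace form of $r$ is perfect on $\fg$;
\item the weights $\chi_1,\dots,\chi_N$ of $r$ satisfy $\langle\chi_1,\mu\rangle>\dots>\langle\chi_N,\mu\rangle$ for some strictly dominant cocharacter $\mu$.
\end{itemize}
For a given highest weight representation with central kernel, the first property excludes finitely many $p$. The second holds, for a suitable ordering, whenever the weights have multiplicity one.

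Let $F'/F$ be a quadratic CM extension, unramified at all finite places and split at $S$. Choose a place of $F'$ above each $v\in S$. Let $\psi\colon G_{F',S}\to\cO^\times$ be a de Rham character such that $\sigma(\rho)=(r\circ\rho)|_{G_{F'}}\otimes\psi$ satisfies $\sigma^c\cong\sigma^\vee(1-N)$ for the universal deformation $\rho$. Take a unitary group in $N$ variables for $F'/F$, compact at infinity and quasi-split at all finite places, with a sufficiently small tame level that is hyperspecial outside $S$. We impose the Taylor--Wiles hypotheses of \cite{BHS1,BHS2}: the representation $\bar\sigma=\sigma(\bar\rho)$ is automorphic of this level, $\bar\sigma(G_{F'(\zeta_p)})$ is adequate, and $\zeta_p$ is not fixed by $\ker(\mathrm{ad}\,\bar\sigma)$.

Let $X'$ be the reduced generic fiber of the polarized deformation ring of $\bar\sigma$, and let $\cT'$ be the space of parameters for $\GL_N$. Let $\cE\subset X'\times\cT'$ be the eigenvariety, normalized so that the second coordinate is the Galois parameter. We use two known facts.
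\begin{enumerate}[label=(E\arabic*)]
\item The map $\cE\to\cT'$ is finite. A point of locally algebraic dominant weight is classical if the gaps between its weights are large enough in terms of its slope. See \cite{Che,Eme06,BHS1}.
\item \cite[Th\'eor\`emes 3.21 and 4.2]{BHS1}, \cite[\S3]{BHS2}. Let $X_v$ be the reduced framed deformation space of $\bar\sigma$ at $v\in S$. There is a morphism $X'\to\prod_{v\in S}X_v\times\D^i$, for some $i$, that is given on the factors $X_v$ by restriction in suitable bases. There is also a union $X_\infty$ of irreducible components of
\[ X_{\mathrm{loc}}=\prod_{v\in S_p}X_\tri(\bar\sigma_v)\times\prod_{v\in S\smallsetminus S_p}X_v\times\D^i \]
whose preimage in $X'\times\cT'$ has the same points as $\cE$.
\end{enumerate}

Define $\iota\colon X\times\cT\to X'\times\cT'$ by $\iota(\rho,\delta)=(\sigma(\rho),(\chi_i\delta_v\cdot\psi_v)_{i,v})$. Let $\cE^G\subset\cE$ be the Zariski closure of the classical points that are images under $\iota$ of trianguline pairs. We call a trianguline pair $(\rho,\delta)$ \emph{generic} if $(\chi_i\delta_v)_i$ is regular for $v\in S_p$, and $\Hom_{G_{F_v}}(r\circ\rho,r\circ\rho(1))=0$ for $v\in S\smallsetminus S_p$.

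\begin{thm}\label{descent}
Let $y$ be a generic trianguline pair with $\iota(y)\in\cE$. Then $y\in\cY$. Every irreducible component $Y$ of $\cY$ through $y$ satisfies the conclusions of Proposition \ref{fredholm} with $m=0$, and $\iota(Y)$ is a closed subspace of $\cE^G$ of dimension $\dim\cW$. In particular $\iota(y)\in\cE^G$.
\end{thm}

\begin{proof}
By the ordering of the $\chi_i$, the representation $r$ maps $B$ to the upper triangular matrices. Since its kernel is central, it embeds the flag variety of $G$ in that of $\GL_N$. A triangulation with regular parameter is the only one with that parameter. Hence the triangulations at $y$ are strict, and $y\in\cY$.

The trianguline pairs are Zariski dense in $Y$. Regularity of the transferred parameters is a Zariski open condition on $Y$, and it holds at $y$. So $\iota$ induces a morphism $Y\to X_{\mathrm{loc}}$. Since $y$ is generic, $X_{\mathrm{loc}}$ is smooth at the image of $y$, and only one irreducible component passes through that point. This component contains the image of the irreducible space $Y$. It belongs to $X_\infty$, because $\iota(y)\in\cE$. By (E2), $\iota(Y)\subset\cE$.

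The trace form makes $\fg_\F$ a direct summand of $\mathfrak{gl}_{N,\F}$. As $p$ is odd, the map $H^1(G_{F,S},\fg_\F)\to H^1(G_{F',S},\mathfrak{gl}_{N,\F})$ is injective. So $R$ is a quotient of the polarized deformation ring of $\bar\sigma$. By (E1), the part of $\cE$ above an affinoid of $\cT'$ is quasi-compact. Therefore $Y$ satisfies condition (a) of Proposition \ref{fredholm}, and (b) is Lemma \ref{dim}. Moreover $Y\to\cT$ is finite by that proposition, and $\cT\to\cT'$ is finite. So $\iota(Y)$ is closed of dimension $\dim\cW$.

Since $\bar\sigma$ is absolutely irreducible, so is $r$, and the $\chi_i-\chi_{i+1}$ lie in the root lattice. Apply Proposition \ref{fredholm}(iii) to the set $\Phi$ consisting of these elements and of the simple roots, on which $\mu$ is positive. For large $C$, the resulting Zariski dense set of points of $Y$ consists of trianguline pairs, by Lemma \ref{smallslope}. Their images are classical by (E1). Hence $\iota(Y)\subset\cE^G$.
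\end{proof}

\begin{rem}
Let $\cE_1\to\cE$ be a finite morphism of eigenvarieties that interpolates the Langlands transfer along $r$. Suppose that its image contains the classical points used to define $\cE^G$; this is a statement about classical automorphic representations. By Theorem \ref{descent}, the image then contains every point of $\cE$ that comes from a generic trianguline lift of $\bar\rho$, whatever its weight and slope.
\end{rem}

\section{Appendix: an analytic lemma}

\begin{lemma}\label{app}
Let $S$ be an open polydisc, and let $Z\subset S\times\A^1$ be a closed analytic subset of pure codimension one contained in $\{|z|\ge1\}$. Then $Z$ is a Fredholm hypersurface, and its image in $S$ is Zariski open. After a finite extension of scalars, every point of $Z$ has an affinoid neighborhood that is finite over a closed polydisc in $S$.
\end{lemma}

\begin{proof}
Let $S'\subset S$ be a closed polydisc, and extend scalars so that $\cO(S')$ is a Tate algebra. For $b\in p^{\Z}$, the ring of functions on $S'\times\{|z|\le b\}$ is factorial, so the ideal of $Z$ in it has a generator $f_b$. The function $f_b(\cdot,0)$ has no zero, and we normalize it to be $1$. For $b'\ge b$, the quotient $f_{b'}/f_b$ is a unit with constant term $1$, so its coefficient of $z^i$ has norm at most $b^{-i}$. Hence the $f_b$ converge, as $b\to\infty$, to an entire series $f=1+\sum a_iz^i$ that generates the ideal of $Z$ over $S'$. An entire unit with constant term $1$ equals $1$, so $f$ is unique. It therefore descends to the original field and glues over $S$.

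A non-constant entire function has a zero. So the image of $Z$ is the complement of the common zero locus of the $a_i$.

Given $(s,z_0)\in Z$, choose $b>|z_0|$ in $p^\Q$ that is not the absolute value of a zero of $f(s,\cdot)$. Then one term of $f(s,\cdot)$ strictly dominates the others on $|z|=b$, and this remains true over a small closed polydisc $S'$ around $s$. By Weierstrass preparation, $Z\cap(S'\times\{|z|\le b\})$ is finite over $S'$.
\end{proof}

\begin{thebibliography}{BHS17b}
\bibitem[Ber02]{Ber02} L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
\bibitem[Ber08]{Ber08} L.~Berger, \emph{Construction de $(\varphi,\Gamma)$-modules: repr\'esentations $p$-adiques et $B$-paires}, Algebra Number Theory 2 (2008).
\bibitem[BHS17a]{BHS1} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
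\bibitem[BHS17b]{BHS2} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{Smoothness and classicality on eigenvarieties}, Invent. Math. 209 (2017).
\bibitem[BHS19]{BHS3} C.~Breuil, E.~Hellmann, B.~Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).
\bibitem[Che11]{Che} G.~Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'ENS 44 (2011).
\bibitem[CC98]{CC} F.~Cherbonnier, P.~Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).
\bibitem[CM98]{CM} R.~Coleman, B.~Mazur, \emph{The eigencurve}, in Galois representations in arithmetic algebraic geometry, Cambridge Univ. Press, 1998.
\bibitem[Col08]{Col} P.~Colmez, \emph{Espaces vectoriels de dimension finie et repr\'esentations de de Rham}, Ast\'erisque 319 (2008).
\bibitem[Con19]{Con19} A.~Conti, \emph{Galois level and congruence ideal for $p$-adic families of finite slope Siegel modular forms}, Compos. Math. 155 (2019).
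\bibitem[Con21]{Con21} A.~Conti, \emph{Lifting trianguline Galois representations along isogenies}, arXiv:2101.02189.
\bibitem[CMQ26]{CMQ} A.~Conti, M.~Moakher, J.~Quast, \emph{The trianguline variety for reductive groups}, arXiv:2607.02215.
\bibitem[Eme06]{Eme06} M.~Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).
\bibitem[Eme11]{Eme} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint, 2011.
\bibitem[EG23]{EG} M.~Emerton, T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215, 2023.
\bibitem[EGH22]{EGH} M.~Emerton, T.~Gee, E.~Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, preprint, 2022.
\bibitem[FF18]{FF} L.~Fargues, J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
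\bibitem[Gao19]{Gao} H.~Gao, \emph{Wach models and overconvergence of \'etale $(\varphi,\Gamma)$-modules}, arXiv:1906.09117.
\bibitem[KPX14]{KPX} K.~Kedlaya, J.~Pottharst, L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem[KW09]{KW} C.~Khare, J.-P.~Wintenberger, \emph{On Serre's conjecture for $2$-dimensional mod $p$ representations of $\mathrm{Gal}(\ovl\Q/\Q)$}, Ann. of Math. 169 (2009).
\bibitem[Kis03]{Kis03} M.~Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).
\bibitem[Kis07]{Kis07} M.~Kisin, \emph{Modularity of $2$-dimensional Galois representations}, in Current developments in mathematics 2005, Int. Press, 2007.
\bibitem[Kis08]{Kis08} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[LTXZ23]{LTXZ} R.~Liu, N.~X.~Truong, L.~Xiao, B.~Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, preprint, 2023.
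\bibitem[Liu07]{Liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).
\end{thebibliography}

\end{document}
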